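\documentclass[11pt]{amsart}
\swapnumbers
\usepackage{amssymb,amsfonts}
\usepackage[mathscr]{eucal}

\title{Rigidity of isogeny modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\makeatletter
\let\c@subsection\c@equation
\makeatother

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\ra}{\rightarrow}
\newcommand{\powser}[1]{[\![#1]\!]}
\newcommand{\laurser}[1]{(\!(#1)\!)}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
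\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\St}{\mathbb{S}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tE}{\widetilde{\mathcal{E}}}
\newcommand{\cI}{\mathscr{I}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\dfn}{\textbf}

\begin{document}

\begin{abstract}
We classify the modules over the rationalized ring of power operations
of a Morava $E$-theory of height $n\geq3$ which are finite over the
coefficients, and on which isogenies act invertibly. They are equivalent
to homogeneous vector bundles with Frobenius on $\PP^{n-1}$. In
particular, each carries a canonical action of the norm one Morava
stabilizer group. Using the modular isogeny complex, we show that the
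classification fails at height $2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a perfect field of characteristic $p$, and let
$L=W(k)[1/p]$, with Frobenius $\sigma$. An \dfn{isocrystal} is a finite
dimensional $L$-vector space with a $\sigma$-linear bijection $F$. When
$k$ is algebraically closed, the theorem of Dieudonn\'e and Manin says
that
\begin{enumerate}
\item every isocrystal is a direct sum of simple ones,
\item the simple ones are indexed by a rational number, the slope.
\end{enumerate}
This can be read as a statement about power operations. The
multiplicative formal group has one subgroup of each rank $p^r$, so the
ring of additive power operations for Morava $E$-theory of height $1$ is
generated over $W(k)$ by a single $\sigma$-linear operator. Its finite
dimensional rational representations, with that operator invertible, are
the isocrystals.

At height $n$ the ring $\Gamma$ of additive power operations is built from
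all finite subgroups of the universal deformation of a formal group.
Rezk proved that $\Gamma$ is Koszul, at height $2$ by means of the modular
isogeny complex \cite{Rez11}, and in general by topological methods
\cite{Rez12}. This provides resolutions of $\Gamma$-modules, but does not
tell us what the modules are.

In this paper we prove an analogue of the Dieudonn\'e--Manin theorem at all
heights $n\geq3$ and all primes. Every module of the appropriate kind is
obtained by linear algebra from isocrystals and from the Hodge filtration
of the formal group. At height $2$, on the other hand, there are
uncountably many further modules.

\subsection{Isogeny modules}

Fix a one-dimensional formal group $G_0/k$ of height $n\geq2$. Let
$A\approx W(k)\powser{u_1,\dots,u_{n-1}}$ be its Lubin--Tate ring, where
$u_j$ is the coefficient of $z^{p^j}$ in the $p$-series $[p](z)$ of the
universal deformation $G$. We regard $G$ as a $p$-divisible group over
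$\Spec A$, and we write $B=A[1/p]$ and $\bar A=A/p$.

Subgroups of $G$ of rank $p^r$ are represented by a ring $A_r$
\cite{Str97}. There are finite flat maps $s,t\colon A\ra A_r$ and a
universal isogeny $f\colon s^*G\ra t^*G$, which deforms the $r$th power of
Frobenius. Given any ring map $x\colon A\ra R$ and a subgroup
$C\subset x^*G$ of rank $p^r$, we write $x/C\colon A\ra R$ for the
composite of $t$ with the map classifying $C$.

A $\Gamma$-module is the same thing as an $A$-module $M$ with $A_r$-linear
maps
\[
f^*\colon t^*M\ra s^*M,\qquad r\geq0,
\]
compatible with identities and with composition of isogenies
\cite{Rez09}. In this paper an \dfn{isogeny module} will mean a
$\Gamma$-module which is a finitely generated $B$-module, and for which all
the maps $f^*$ are bijective. Since every isogeny divides a power of $p$,
it is enough to ask that the operation $\Psi\colon M\ra M$ attached to the
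subgroup $G[p]$ be bijective. (Some condition of this kind is needed, as
the operations could otherwise all be zero.) We write $\cI$ for the
category of isogeny modules.

An isocrystal $D$ gives an isogeny module $D\otimes_LB$, on which
isogenies of degree $p^r$ act by $F^r$; we denote it again by $D$. The
rational contravariant Dieudonn\'e module $H$ of $G$ is an isogeny module
of rank $n$, and its Hodge filtration is an exact sequence
\begin{equation}\label{eq:hodge}
0\ra\omega\ra H\ra Q\ra0
\end{equation}
in $\cI$, where $\omega$ is the module of invariant differentials. Put
$\Omega=\Hom_B(Q,\omega)$. We call the class of \eqref{eq:hodge} in
$\Ext^1_\cI(B,\Omega)$ the \dfn{Hodge class}. For each dominant weight
$\lambda$ of $GL_{n-1}$, the irreducible algebraic representation
$S_\lambda$ gives an isogeny module $S_\lambda(Q)$.

\subsection{Homogeneous bundles}
\label{subsec:homogeneous}

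Let $\DD$ be the contravariant Dieudonn\'e isocrystal of $G_0$, and let
$\PP$ be the projective space of lines in $\DD$, with tautological
sequence
\[
0\ra\O(-1)\ra\DD\otimes\O\ra\cQ\ra0.
\]
The Frobenius of $\DD$ induces semilinear automorphisms $\Phi$ of $\PP$
and of $SL(\DD)$. An \dfn{$F$-bundle} is a vector bundle $V$ on $\PP$ with
an isomorphism $F\colon\Phi^*V\ra V$. A \dfn{homogeneous $F$-bundle} is an
$SL(\DD)$-equivariant vector bundle with an equivariant isomorphism
$F\colon\Phi^*V\ra V$. We write $\cF$ and $\cH$ for the two categories.

Over the rigid generic fiber $X$ of $\Spf A$ there is a canonical
isomorphism $H\approx\DD\otimes\O_X$, under which isogenies of degree
$p^r$ act by $F^r$ \cite{GH94}, \cite[Ch.~5]{RZ96}. The line $\omega$ then
defines the Gross--Hopkins period map $\pi\colon X\ra\PP$. The matrix of
this isomorphism is unbounded, and so is not defined over $B$. Its
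determinant is a unit of $B$, since an invertible analytic function on an
open polydisc has constant absolute value.

Thus the frames $\beta\colon\DD\otimes B\ra H$ of determinant one form an
$SL(\DD)$-torsor over $\Spec B$. This torsor maps equivariantly to $\PP$ by
$\beta\mapsto\beta^{-1}(\omega)$. Given $V\in\cH$, we pull it back to the
torsor and descend, obtaining a $B$-module $V_B$. An isogeny of degree
$p^r$ acts on frames by $\beta\mapsto f^*\beta F^{-r}$, so $V_B$ is an
isogeny module. The functor $V\mapsto V_B$ is exact, preserves tensor
products, and takes the tautological sequence to \eqref{eq:hodge}.

\subsection{Main theorem}

\begin{thm}\label{main-thm}
Let $p$ be any prime. In \textup{(2)--(4)}, assume that $k$ is
algebraically closed.
\begin{enumerate}
\item If $n\geq3$, then $V\mapsto V_B$ is an equivalence of tensor
categories $\cH\ra\cI$.
\item If $n\geq3$, the simple isogeny modules are the modules
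$S_\lambda(Q)\otimes D$, where $D$ is a simple isocrystal. They are
classified by $\lambda$ and the slope of $D$.
\item If $n\geq3$ and $M,N$ are semisimple isogeny modules, then the Hodge
class induces an isomorphism
\[
\Hom_\cI(M\otimes\Omega,N)\approx\Ext^1_\cI(M,N).
\]
\item If $n=2$, then $\cH\ra\cI$ is fully faithful but is not an
equivalence. The space $\Ext^1_\cI(B,\Omega^\vee)$ has infinite dimension
over $\Q_p$, and there are uncountably many isomorphism classes of isogeny
modules of rank $2$.
\end{enumerate}
\end{thm}

Finite generation over the ring $B$ of \emph{bounded} functions is
essential here. Vector bundles on $X$ with an invertible action of
isogenies correspond to arbitrary $F$-bundles on $\PP$
\eqref{prop:descent}.

\subsection{Proofs of (2) and (3)}

\begin{proof}[Proof of (2) and (3) using (1)]
Equivariant bundles on $\PP$ are representations of the stabilizer $P$ of a
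line. The Levi quotient of $P$ is $GL_{n-1}$, so the simple ones are the
$S_\lambda(\cQ)$. Each of these is an $F$-bundle. Hence the socle of the
equivariant bundle underlying an object of $\cH$ is a subobject of the form
$\bigoplus S_\lambda(\cQ)\otimes D_\lambda$. This describes the simple
objects of $\cH$, and gives (2).

The unipotent radical of $P$ is abelian, and is the fiber of
$\Omega_\PP=\Hom(\cQ,\O(-1))$. For a semisimple representation $Y$ of $P$
we therefore have $H^1(P,Y)=\Hom_P(\Omega_\PP,Y)$, the universal class
being that of the tautological sequence. Taking $F$-invariants, as in
\eqref{lemma:F-bundles} below, gives (3).
\end{proof}

\subsection{The proof of (1)}
\label{subsec:reduction}

It suffices to treat algebraically closed $k$. Indeed, morphisms on both
sides are the Galois invariants of morphisms over $\bar k$. Suppose that
$M\in\cI$ becomes $V_B$ over $\bar k$. Then Galois acts semilinearly on
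$V$. For a local map $x\colon A\ra W(k)$ of $W(k)$-algebras, the fiber of
$V$ at $\pi(x)$ is the base change of $x^*M$. The action of the stabilizer
of $\pi(x)$ on this fiber is Galois invariant, hence defined over $L$. The
same then holds for $F$, and for the isomorphism with $M$.

In \S\ref{sec:period} we reduce (1) to the following two statements.
\begin{enumerate}
\item[(A)] The modules $S_\lambda(Q)\otimes D$, with $D$ simple, are simple
and pairwise non-isomorphic, and $\End_\cI(B)=\Q_p$. There are no other
simple isogeny modules.
\item[(B)] If $N$ is simple, every class in $\Ext^1_\cI(B,N)$ is the image
of the Hodge class under a map $\Omega\ra N$.
\end{enumerate}

To prove these we restrict an isogeny module to the height $2$
Lubin--Tate disc transverse to the generic point of the height $2$ locus.
When $n\geq3$ this locus has positive dimension, and its monodromy is the
whole of the height $2$ stabilizer group. The restricted module thus
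acquires a large group of symmetries, although the original module was
given none. This is what fails when $n=2$.

In \S\ref{sec:ordinary} we attach to an isogeny module a representation of
the fundamental group of the ordinary locus. In \S\ref{sec:height-two} we
construct the transverse disc, and show that a section on the ordinary
locus extends everywhere as soon as it extends over that disc
\eqref{lemma:gluing}. In \S\ref{sec:slopes} we use the symmetries to
extend the part of largest slope over the disc \eqref{prop:top-local}.
Statements (A) and (B) are proved in \S\ref{sec:simple} and
\S\ref{sec:extensions}. Part (4) of \eqref{main-thm} is proved in the
Appendix.

\subsection{Applications to algebraic topology}

Let $E$ be the Morava $E$-theory of $G_0/k$, so that $\pi_0E=A$ and
$\omega=\widetilde E^0(S^2)[1/p]$. If $R$ is a $K(n)$-local commutative
$E$-algebra, then $\pi_0R$ is a commutative algebra in $\Gamma$-modules
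\cite{Str98,AHS04,Rez09}. Extension groups of modules of operations are
the input to calculations of spaces of maps between such algebras
\cite{Rez14}, and of unstable $v_n$-periodic homotopy \cite{BR20}.

The Morava stabilizer group $\Aut(G_0)$ acts on the $E$-cohomology of a
space, but there is no evident reason for it to act on the homotopy of an
arbitrary $E$-algebra. The theorem produces such an action rationally. Let
$\St^1\subset\Aut(G_0)$ be the subgroup of elements of reduced norm one.

\begin{cor}
Let $n\geq3$.
\begin{enumerate}
\item Every isogeny module has a semilinear action of $\St^1$ which commutes
with isogenies. It is natural, is compatible with tensor products, and is
the usual action on $\omega$ and $H$.
\item Let $R$ be a $K(n)$-local commutative $E$-algebra such that
$\pi_0R[1/p]$ is finite over $B$, with $\Psi$ acting bijectively. Then
$\St^1$ acts naturally on $\pi_0R[1/p]$ by ring automorphisms.
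\item Let $k$ be algebraically closed. The group of invertible isogeny
modules is free abelian on $\omega$ and $\det\DD$. An isogeny module of
rank less than $n-1$ is a direct sum of modules $\omega^a\otimes D$.
\end{enumerate}
\end{cor}
\begin{proof}
The action of $\St^1$ on $H$ commutes with isogenies, and preserves $\omega$
and the trivialization of $\det H$. It therefore acts on the torsor of
frames over $\PP$, and so on each $V_B$. This gives (1), and (2) follows by
naturality. For (3), note that $\det Q\approx\omega^{-1}\otimes\det\DD$,
that $\det\DD$ has slope $1$, and that an $S_\lambda$ of dimension less
than $n-1$ is a power of the determinant. By (3) of \eqref{main-thm} there
are no extensions among the modules $\omega^a\otimes D$.
\end{proof}

\subsection{Earlier work and sources of ideas}

The modules $\omega$ and $\det\DD$ are the basic examples in Rezk's account
of the subject \cite{Rez14}. The module $A$ itself is the object of the
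cofreeness theorem \cite{BSY22,Rez26}. We know of no earlier
classification of isogeny modules at a height greater than $1$.

The bundles $V_B$ go back to Gross and Hopkins \cite{GH94}, who studied them
as bundles equivariant for the stabilizer group. Equivariant bundles on $X$
have since been studied in connection with the Drinfeld tower; see
\cite{Tay25}. The ideals of $A$ invariant under the stabilizer group are
treated in \cite{Ma26}. The statements about isogeny-invariant subsets in
the proofs of \eqref{prop:projective} and \eqref{lemma:newton} are much
easier analogues of those results. In all of this work the action of the
stabilizer group is part of the data.

The difference between $n=2$ and $n\geq3$ resembles that between rank one
and higher rank in Margulis superrigidity. The idea of recovering an object
from its extreme slope is taken from de Jong \cite{dJ98}, whose reverse
filtration we use, and from the proofs of Kedlaya's minimal slope
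conjecture \cite{Tsu23,DA23}. Our use of $\Psi$ as a partial Frobenius is
modelled on Drinfeld's lemma, and \eqref{lemma:imperfect} on the
decompletion arguments of Sen and of Cherbonnier and Colmez \cite{CC98}.

\section{Isogeny modules and the period map}
\label{sec:period}

From now on $k$ is algebraically closed. In this section and the next we
allow any $n\geq2$.

\begin{prop}\label{prop:projective}
Every isogeny module is projective over $B$. The category $\cI$ is abelian,
it has tensor products and duals, and its objects have finite length.
\end{prop}
\begin{proof}
Let $J$ be a Fitting ideal of an isogeny module, and let $I=J\cap A$. The
ideals $s(I)A_1$ and $t(I)A_1$ agree after inverting $p$. By flatness the
quotients by them have no $p$-torsion, so they are equal. Apply the map
$A_1\ra\bar A$ which classifies the kernel of Frobenius. We find that the
image $\bar I\subset\bar A$ of $I$ is generated by the $p$th powers of its
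elements. By Nakayama's lemma it is $0$ or $\bar A$. In the first case
$I=pI$, so $I=0$. Thus every Fitting ideal is $0$ or $B$, and the module is
projective. Since $s$ and $t$ are flat, kernels and cokernels of morphisms
lie in $\cI$, and the rest follows.
\end{proof}

\begin{prop}\label{prop:descent}
Pullback along $\pi$ is an equivalence from $\cF$ to the category of vector
bundles on $X$ with an invertible action of isogenies.
\end{prop}
\begin{proof}
Let $X_i$ be the twist of $X$ by $\sigma^i$, so that
$\mathcal{M}=\coprod_{i\in\Z}X_i$ is the generic fiber of the
Rapoport--Zink space of $G_0$. The period map $\mathcal{M}\ra\PP$ is a
surjective \'etale covering, and $\mathcal{M}\times_\PP\mathcal{M}$
classifies pairs for which the given quasi-isogeny of special fibers lifts
\cite{GH94}, \cite[5.37]{RZ96}, \cite[\S7]{dJ95}. Such a lift is uniquely a
power of $p$ times an isogeny whose kernel does not contain $G[p]$. An
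invertible action of isogenies on a bundle over $X$ is therefore a descent
datum on the union of its twists, compatible with the identifications
$\sigma^*X_i=X_{i+1}$. The claim follows from \'etale descent and rigid
GAGA.
\end{proof}

We obtain an exact tensor functor $M\mapsto M^\natural$ from $\cI$ to
$\cF$, natural in $G_0/k$, such that $\pi^*M^\natural$ is the
analytification of $M$. We have $(V_B)^\natural=V$.

\begin{lemma}\label{lemma:F-bundles}
For $i=0,1$ we have
\[
\Ext^i_\cF(\O,V)=H^i(\PP,V)^{F=1},\qquad
\Ext^i_\cH(\O,V)=\bigl(H^i(\PP,V)^{SL(\DD)}\bigr)^{F=1}.
\]
If $n=2$, every $F$-bundle has the form $\bigoplus_a\cQ^a\otimes D_a$.
\end{lemma}
\begin{proof}
The formulas hold because $SL(\DD)$ is reductive, and $F-1$ is surjective
on every isocrystal, in particular on $H^0$. If $n=2$, the
Harder--Narasimhan filtration is stable under $F$ and has quotients
$\cQ^a\otimes D_a$. It splits as a filtration of bundles, so it splits in
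$\cF$ by the first formula.
\end{proof}

\begin{prop}\label{prop:reduction}
Statements \textup{(A)} and \textup{(B)} imply that $\cH\ra\cI$ is an
equivalence. The first sentence of \textup{(A)} implies that it is fully
faithful.
\end{prop}
\begin{proof}
For $V\in\cH$ and $i=0,1$, consider
\[
\Ext^i_\cH(\O,V)\ra\Ext^i_\cI(B,V_B)\ra H^i(\PP,V)^{F=1}
\ra\Ext^i_\cH(\O,V),
\]
where the last map is the projection onto $SL(\DD)$-invariants. The
composite is the identity. So
$\Ext^i_\cI(B,V_B)=\Ext^i_\cH(\O,V)\oplus Z^i(V)$ naturally in $V$, and the
functors $Z^i$ are half exact. The first sentence of (A) shows that $Z^0$
vanishes on simple objects, and (B) does the same for $Z^1$. Hence they
vanish identically. Using duals, we see that $\cH\ra\cI$ is bijective on
all $\Hom$ and $\Ext^1$ groups. Its image contains the simple objects by
(A), and so contains all objects by induction on length.
\end{proof}

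\section{The ordinary locus}
\label{sec:ordinary}

\subsection{Split lifts}

Let $x\colon A\ra\kappa$ be a ring map, not necessarily local, to an
algebraically closed field of characteristic $p$. Then $x^*G$ is the
product of a formal group $G_x$ and a constant group. Let $R_x$ be the
Lubin--Tate ring of $G_x$.

\begin{lemma}\label{lemma:split}
There is a unique lift $\iota_x\colon A\ra R_x$ of $x$ such that the
deformation $\iota_x^*G$ of $x^*G$ is the product of the universal
deformation of $G_x$ with a constant group. It is natural in $\kappa$. If
$C$ is the universal subgroup of rank $p^r$ of the first factor, then
$(s\iota_x)/C=t\iota_x$. If $C$ is a finite subgroup of the second factor,
then $\iota_x/C=\iota_{x/C}$.
\end{lemma}
\begin{proof}
The $u_j$ are a $p$-basis of $\bar A$. So $A/p^m$ is formally smooth over
$\Z/p^m$ for the discrete topology, with differentials free on the $du_j$.
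The Kodaira--Spencer map of $G$ is an isomorphism at the closed point, and
hence everywhere. By the deformation theory of $p$-divisible groups
\cite{Ill85}, lifts of $x$ to an artinian local ring with residue field
$\kappa$ correspond bijectively to deformations of $x^*G$. This gives
existence and uniqueness. In each of the two formulas, both sides classify
the same deformation.
\end{proof}

In particular, $\iota_x^*$ takes isogeny modules for $G_0$ to isogeny
modules for $G_x$. If $G_x$ has height $1$, then $R_x=W(\kappa)$ and
$M_x=\iota_x^*M$ is an isocrystal over $\kappa$. For a finite group $C$ of
$\kappa$-points of $x^*G$, we get an isomorphism of isocrystals
\begin{equation}\label{eq:isogeny-invariance}
M_{x/C}\approx M_x,
\end{equation}
natural in $\kappa$.

\subsection{Frobenius}
\label{subsec:frobenius}

Let $U=\Spec\bar A[1/u_1]$, and let $A^\ord$ be the $p$-completion of
$A[1/u_1]$. Over $A^\ord$ the group $G$ has a unique multiplicative subgroup
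of rank $p$. The quotient by it defines a lift of Frobenius $\varphi$ on
$A^\ord$, and a semilinear operator $\varphi$ on $M\otimes_AA^\ord$.

The ring $A_1$ is a domain, since it is flat over $A$ and generic monodromy
is transitive on subgroups of order $p$ \cite[2.1]{Sch10}. So the map
$A_1\ra A^\ord$ classifying the multiplicative subgroup is injective. In
characteristic $0$, every isogeny factors \'etale locally into isogenies of
degree $p$. We conclude that \emph{a $B$-linear map of isogeny modules
which commutes with $\varphi$ is a morphism in $\cI$}.

Let $\widetilde A=W(\bar A[1/u_1]^\perf)$. There is a unique
$\varphi$-equivariant map $A^\ord\ra\widetilde A$ lifting the inclusion, and
by \eqref{lemma:split} it specializes to $\iota_x$ at each geometric point
$x$ of $U$. Thus $\widetilde M=M\otimes_A\widetilde A$ is an isocrystal over
$U^\perf$, with fibers $M_x$.

We will use the following facts about isocrystals over a perfect scheme
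\cite[Theorem I.2.1]{FS21}. The Newton strata are locally closed, and an
isocrystal with constant Newton polygon is pro-\'etale locally constant.

\begin{lemma}\label{lemma:newton}
The Newton polygon of $\widetilde M$ is constant on $U$.
\end{lemma}
\begin{proof}
Let $Z\subset U$ be the closed set where the polygon differs from the
generic one, and suppose that it is not empty. Choose a non-zero
$h\in\bar A$ vanishing on $Z$, and a local map
$x\colon\bar A\ra k\powser{\tau}$ which takes the generic point into $Z$.
Let $v$ be the valuation on an algebraic closure of $k\laurser{\tau}$. The
points of $x^*G$ over this field form a group $(\Q_p/\Z_p)^{n-1}$, which we
identify with a subset of the maximal ideal by means of the coordinate $z$.

For a finite subgroup $C$, the map $x/C$ is again a local map to the
valuation ring. It kills $h$, by \eqref{eq:isogeny-invariance}. We will
choose $C$ so that all the ratios $v(u_j)/v(u_{j+1})$ at $x/C$ are as large
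as we please. The monomial of $h$ with lexicographically least exponent then
has smaller valuation than all the others, which is a contradiction.

Write $a\asymp b$ if $a/b$ lies between positive constants depending only on
$x$. We always have $v([p]P)\geq pv(P)$. We have $v([p]P)=p^nv(P)$ once
$v(P)$ is less than the valuations of all the roots of $[p](z)$. Hence
$v(P)\asymp p^{-nm}$ for $P$ of order $p^m$, $m\geq1$.

Choose integers $0<a_1<\dots<a_{n-1}$, and put
$C=\bigoplus_jp^{-a_j}\Z/\Z$. The image of a point $P$ in $(x^*G)/C$ has
valuation $\sum_{P'\in P+C}v(P')$. Suppose that
\[
P=(c_1p^{-a_1-1},\dots,c_jp^{-a_j-1},0,\dots,0),\qquad p\nmid c_j.
\]
The coset $P+C$ contains no point of order less than $p^{a_j+1}$, and for
$m>a_j$ it contains $\lvert C[p^m]\rvert$ points killed by $p^m$. Since
$\lvert C[p^{m+1}]\rvert\leq p^{n-1}\lvert C[p^m]\rvert$, the image of $P$
has valuation $\asymp w_j$, where
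\[
w_j=p^{-na_j}\lvert C[p^{a_j}]\rvert,\qquad
w_j/w_{j+1}\geq p^{a_{j+1}-a_j}.
\]
These images and $0$ are the roots of the $p$-series at $x/C$, each with
multiplicity $p$. If the gaps $a_{j+1}-a_j$ are large, its Newton polygon
therefore has a vertex at each $p^j$, and $v(u_j)\asymp w_j$.
\end{proof}

By the \dfn{slopes} of $M$ we will mean the slopes of this polygon.

\subsection{Monodromy}
\label{subsec:monodromy}

For a field $K$ we write $\Gal(K)=\Aut(\bar K/K)$. For $1\leq h<n$ let
$S_h=k\powser{u_h,\dots,u_{n-1}}$, with fraction field $K_h$. Let $T_h$ be
the Tate module of $G(\bar K_h)$, which has rank $n-h$. Let $K_{h,m}$ be the
field generated over $K_h$ by the $p^m$-torsion points, and let $S_{h,m}$ be
the integral closure of $S_h$ in it. The following are due to Drinfeld and
Strauch \cite[\S\S3--4]{Sch10}. (They are stated there for $k=\bar\F_p$, and
follow in general by base change.)
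\begin{enumerate}
\item[(a)] The extension $K_{h,m}/K_h$ is normal, with automorphism group
$GL(T_h/p^m)$.
\item[(b)] For $m\geq1$, $S_{h,m}$ is the power series ring over $k$ on the
coordinates of a basis of the $p^m$-torsion points.
\item[(c)] The decomposition group of a prime of $S_{1,m}$ over $(u_1)$ is the
full stabilizer of the rank one summand of $T_1/p^m$ consisting of the points
which vanish at that prime.
\end{enumerate}

By Dieudonn\'e--Manin, the fiber of $\widetilde M$ over $\bar K_1$ descends
canonically to an isocrystal $\LL(M)$ over $k$, on which $\Gal(K_1)$ acts.
Since $U$ is normal and connected, \eqref{lemma:newton} shows that this is a
continuous action of $\pi_1(U)$. It also shows that equivariant maps of
isocrystals $\LL(M)\ra\LL(N)$ are the same as $\varphi$-equivariant maps
$\widetilde M\ra\widetilde N$.

The functor $\LL$ is exact and faithful. At a split lift, $Q$ is the
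Dieudonn\'e module of the constant factor. So $Q$ has slope $0$, $\omega$ has
slope $1$, and
\[
\LL(S_\lambda(Q)\otimes D)=S_\lambda(T_1^\vee[1/p])\otimes_{\Q_p}D.
\]
In view of (a), the first sentence of (A) follows. We also see that $\LL$ is
fully faithful on direct sums of modules of this form.

\section{Deformations along the height $2$ locus}
\label{sec:height-two}

From now until the Appendix we assume $n\geq3$.

\subsection{The transverse disc}

Let $\kappa=\bar K_2$, and let $\iota\colon A\ra A'$ be the split lift of
$A\ra\kappa$. We use primes for objects attached to the height $2$
Lubin--Tate ring $A'$; thus we have $G'$, $B'$, $\cI'$, $Q'$, $\Omega'$, $X'$
and $\PP'$. We have $\iota^*G=G'\times(T_2\otimes\Q_p/\Z_p)$, and so
\begin{equation}\label{eq:restriction}
\iota^*H=H'\oplus(T_2^\vee\otimes B'),\qquad
\iota^*Q=Q'\oplus(T_2^\vee\otimes B').
\end{equation}

Identify the special fiber of $G'$ with the formal group of a standard
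supersingular curve in the sense of \cite[\S3]{Rez11}. Such a curve is
defined over $\F_{p^2}$ and has $F^2=-p$. Let $\St'$ be the automorphism
group of its formal group. We have $A'=W(\kappa)\powser{u}$, with $u$ defined
over $W(\F_{p^2})$. From here on $\Psi$ denotes the operation attached to
$G'[p]$. It acts on $A'$ by $\sigma^2$ on coefficients, and fixes $u$.

The group $\cG=\Gal(K_2)$ acts on $A'$, fixing $\iota(A)$. It acts on
$W(\kappa)$ in the evident way, and on $W(k)\powser{u}$ through the monodromy
homomorphism $\rho\colon\cG\ra\St'$. By naturality, \emph{for every
$M\in\cI$ the group $\cG$ acts semilinearly on $\iota^*M$, commuting with
isogenies}.

\begin{lemma}\label{lemma:gross}
The map $\rho$ is surjective. If $\cG_0$ is the kernel of
$\cG\ra GL(T_2)$, then $\rho(\cG_0)$ contains the commutator subgroup of
$\St'$.
\end{lemma}
\begin{proof}
Take the split lift at a geometric generic point of the height $3$ locus,
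with residue field $\kappa_3$. It embeds $K_2$ in a field
$\kappa_3\laurser{\tau}$. Over $\kappa_3\powser{\tau}$, the group $G$ is the
product of a constant group with the universal deformation of a height $3$
group along its locus of height $\geq2$. For that deformation, Gross proved
that $\Gal(\kappa_3\laurser{\tau})\ra\St'$ is surjective \cite[\S3]{Gro79};
see also \cite[\S2]{Tor03}. The same group acts on $T_2$ through an abelian
quotient, so its commutator subgroup maps into $\cG_0$.
\end{proof}

\subsection{Two lemmas}

Let $K'=\kappa\laurser{u}$. Since $u_1$ and $u$ are Hasse invariants, $\iota$
takes $u_1$ to a uniformizer of $K'$, and so embeds $K_1$ in $K'$. Take
$\bar K_1\subset\bar K'$. This chooses a place of $\bar K_1$ over $(u_1)$,
and a decomposition
\[
T_1=T'\oplus T_2,
\]
where $T'$ is the Tate module of $G'(\bar K')$. The group $\Gal(K')$ acts
trivially on $T_2$. It acts on $T'$ by a character $\chi$, which is onto
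$\Z_p^\times$ by (a) of \S\ref{subsec:monodromy} applied to $G'$.

\begin{lemma}\label{lemma:inertia}
An element of the inertia group of this place which acts trivially on $T_1$
is the restriction of an element of $\Gal(K')$.
\end{lemma}
\begin{proof}
We first show that $K_{2,\infty}=\bigcup_mK_{2,m}$ is perfect. The
Weierstrass polynomial of $[p](z)$ over $S_2$ is $\prod_P(z-P)^{p^2}$, the
product being over the $p$-torsion points. Its non-leading coefficients
generate the maximal ideal of $S_2$. Hence $S_2\subset S_{2,1}^p$. As
$[p](z)$ is a series in $z^{p^2}$, statement (b) now gives
$S_{2,m}\subset S_{2,m+1}^p$ for all $m$.

Let $K\subset K'$ be generated by the strict henselization of
$\bar A_{(u_1)}$ and the coordinates of the points of the constant factor of
$\iota^*G$. This is a henselian field containing a uniformizer of $K'$. Its
residue field contains $K_2^\sep$ and $K_{2,\infty}$, and so is $\kappa$.
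Thus $K'$ is the completion of $K$, and $\Gal(K')=\Gal(K)$. An element as in
the statement fixes $K$.
\end{proof}

Let $\O_\cE$ be the $p$-completion of $A'[1/u]$, with its lift of Frobenius
$\varphi$. It embeds $\varphi$-equivariantly in $W(K'^{\,\perf})$, as does
$\widetilde A$. The two resulting embeddings of $A$ agree by
\eqref{lemma:split}.

\begin{lemma}\label{lemma:gluing}
Inside $W(K'^{\,\perf})$ we have $\widetilde A\cap A'=A$. Consequently
$\widetilde M\cap\iota^*M=M$ for every $M\in\cI$.
\end{lemma}
\begin{proof}
We claim that if $h\in K_1$ is a $p$th power in $K'$, then it is a $p$th
power in $K_1$. The Kodaira--Spencer map identifies the tangent space of $U$
over $\bar K_1$, equivariantly for $\Gal(K_1)$, with the tensor product of
$(T_1/p)^\vee$ and the Lie algebra of $G$. Under this identification
$\partial/\partial u$ spans the line determined by a functional
$T_1/p\ra\F_p$ with kernel $T_2/p$. The form $dh$ kills this line, and hence
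kills its Galois conjugates. These span the tangent space, by (a). So $dh=0$,
which proves the claim.

It follows that $\bar A[1/u_1]^\perf\cap K'=\bar A[1/u_1]$. Since $u_1$ is a
uniformizer of $K'$, we get $\bar A[1/u_1]^\perf\cap\kappa\powser{u}=\bar A$.
This is the first assertion modulo $p$, and the assertion itself follows by
successive approximation. The second holds because $M$ is projective.
\end{proof}

\section{Slopes on the transverse disc}
\label{sec:slopes}

\subsection{Recollections}
\label{subsec:recollections}

Put $\cE=\O_\cE[1/p]$ and $\tE=W(K'^{\,\perf})[1/p]$. Let
$\cE^\dagger\subset\cE$ be the field of bounded analytic functions on
variable annuli $r<\lvert u\rvert<1$. By the theory of the canonical subgroup
\cite[\S3]{Kat73}, $\varphi$ preserves $\cE^\dagger$. For $r$ close to $1$
the Gauss norms satisfy $\lvert\varphi(h)\rvert_{r^{1/p}}=\lvert h\rvert_r$.

We need two results on slopes.
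\begin{enumerate}
\item[(i)] A finite dimensional $\cE$-vector space with a $\varphi$-linear or
$\Psi$-linear operator, given by an invertible matrix, has a canonical
filtration with isoclinic quotients. For $\Psi$ the filtration splits, and
for $\varphi$ it splits over $\tE$. If the operator $\theta$ is isoclinic of
slope $c/d$, then $p^{-c}\theta^d$ has matrix in $GL(\O_\cE)$ in some basis
\cite[\S14.4]{Ked10}.
\item[(ii)] For a $\varphi$-module over $\cE^\dagger$, the summand of largest
slope over $\tE$ is defined over the overconvergent Witt vectors of the
completion of $\bar K'$, with $p$ inverted. This is the first step of de
Jong's reverse filtration \cite[5.5]{dJ98}, \cite[\S5.4]{Ked05}. That field
meets $\cE$ in $\cE^\dagger$ \cite[\S\S2.2--2.3]{Ked05}. So if the summand is
defined over $\cE$, it is defined over $\cE^\dagger$.
\end{enumerate}

The next lemma is a standard estimate from the same circle of ideas.

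\begin{lemma}\label{lemma:bounded}
Let $N\in\cI'$ have slopes $\geq0$. If $g$ is an analytic section of $N$ on
$X'$ with $\varphi g-g\in N\otimes\cE^\dagger$, then $g\in N$. If the slopes
are positive and $\varphi g=g$, then $g=0$.
\end{lemma}
\begin{proof}
There is a $\varphi$-stable lattice in $N\otimes\cE$, and by density it has a
basis in $N\otimes\cE^\dagger$. In this basis the matrix of $\varphi$ has
Gauss norm at most $r^{-a}$ for $r$ close to $1$, with $a\geq0$ a constant.
Thus
\[
\lvert g\rvert_{r^{1/p}}\leq\max(r^{-a/p}\lvert g\rvert_r,\,b)
\]
for some constant $b$. Iterating, we see that $g$ is bounded on the circles
of radius $r^{1/p^i}$. So $g$ is bounded on $X'$. If the slopes are positive,
then $\varphi$ is topologically nilpotent on $N\otimes\cE$, and has no
non-zero fixed vector.
\end{proof}

\begin{lemma}\label{lemma:isoclinic}
An isoclinic object $N$ of $\cI'$ has the form
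$\bigoplus_aQ'^{\,a}\otimes D_a$.
\end{lemma}
\begin{proof}
By \eqref{lemma:F-bundles}, $N$ is analytically isomorphic to a sum of
modules $N_i=Q'^{\,a_i}\otimes D_i$ with $D_i$ simple. The inclusions and
projections are non-zero $\varphi$-invariant analytic sections of
$\Hom(N_i,N)$ and $\Hom(N,N_i)$. These modules are isoclinic, of opposite
slopes. By \eqref{lemma:bounded} both slopes are $0$, and both sections are
defined over $B'$.
\end{proof}

\subsection{The part of largest slope}

Let $\Pi=\cG\times\Psi^\Z$. For $M\in\cI$, this group acts on
$M\otimes_A\cE$ and on $M\otimes_A\tE$, commuting with $\varphi$.

\begin{lemma}\label{lemma:imperfect}
Every $\Pi$-invariant element of $M\otimes_A\tE$ lies in $M\otimes_A\cE$.
\end{lemma}
\begin{proof}
Let $\widetilde\Pi$ be the group of pairs consisting of an element of $\Pi$
and an extension of its action on $K'$ to $K'^{\,\sep}$. We begin with two
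observations.

First, an element of $K'^{\,\sep}$ fixed by a subgroup of finite index of
$\widetilde\Pi$ is algebraic over $\F_p$. Indeed, the coefficients of its
minimal polynomial over $K'$ are fixed by a power of $\Psi$. So they lie in
some $\F_q\laurser{u}$, where they are fixed by a subgroup of finite index of
$\St'$ \eqref{lemma:gross}. If one of them were non-constant, then
$\F_q\laurser{u}$ would be finite over the fixed field, and a subgroup of
finite index of $\St'$ would act trivially on $\F_q\powser{u}$. This
non-abelian subgroup would then embed in the automorphism group of the
generic fiber, which is a formal group of height $1$. That is impossible.

Second, over $K'^{\,\sep}$ the group $G'[p]$ is an extension of $\Z/p$ by
$\mu_p$, classified by an element $\xi$ modulo $p$th powers. The non-zero
roots of $[p](z)$ satisfy an Eisenstein polynomial in $z^p$, so the extension
does not split. Thus $\eta=d\xi/\xi$ is a non-zero form, which
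$\widetilde\Pi$ preserves up to $\F_p^\times$. It is fixed by the Cartier
operator, and so is not exact.

We now show that $(N\otimes_\cE\tE/\cE)^\Pi=0$ for every subquotient $N$ of
$M\otimes\cE$ stable under $\varphi$ and $\Pi$. By (i) and left exactness, we
may suppose that $N$ is isoclinic for both $\varphi$ and $\Psi$. If the slope
of $\Psi$ is not $0$, then $\Psi$ or its inverse is topologically nilpotent,
and there are no invariants. Otherwise, let $\theta=p^{-c}\varphi^d$ have
slope $0$. A finitely generated $A$-lattice in $M$ gives a $\cG$-stable
lattice in $N$. Its translates under the $\Psi^i$, $i\in\Z$, and the
$\theta^j$, $j\geq0$, span a lattice $\Lambda$ which is stable under $\Pi$
and $\theta$.

A non-zero invariant can be scaled so as to give a non-zero invariant in
$(\Lambda/p)\otimes(K'^{\,\perf}/K')$. The space
$(\Lambda/p)\otimes K'^{\,\sep}$ is spanned by its finitely many
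$\theta$-fixed vectors. Choose a basis among these, and pass to the subgroup
of finite index of $\widetilde\Pi$ which fixes this basis and $\eta$. Some
coordinate of our invariant is a non-zero invariant class in
$\bar K'/K'^{\,\sep}$. Represent it by $y$, and let $j\geq1$ be least such
that $y^{p^j}\in K'^{\,\sep}$. The form $d(y^{p^j})$ is non-zero and depends
only on the class of $y$, so it is invariant. By the first observation it is
a constant multiple of $\eta$. This contradicts the second.
\end{proof}

\begin{prop}\label{prop:top-local}
Let $M\in\cI$ be non-zero, with largest slope $c$. The summand of slope $c$ of
$M\otimes_A\tE$ is the base change of a subobject of $\iota^*M$ in $\cI'$.
This subobject has the form $\bigoplus_aQ'^{\,a}\otimes D_a$.
\end{prop}
\begin{proof}
The projector onto the summand is $\Pi$-invariant. By
\eqref{lemma:imperfect}, applied to $\End_B(M)$, it is defined over $\cE$. By
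(ii) the summand is therefore defined over $\cE^\dagger$. It gives a subbundle
$W$ of $\iota^*M$ over an annulus $Y=\{r<\lvert u\rvert<1\}$, which is stable
under $\Pi$ and, near the boundary, under $\varphi$. Let
$V=(\iota^*M)^\natural$, a bundle on the projective line $\PP'$ over
$L'=W(\kappa)[1/p]$. We will show that $W$ is pulled back from a subbundle of
$V$.

\emph{Descent to a local field.}
The spaces $X'$ and $\PP'$ and the period map $\pi'$ are defined over
$\Q_{p^2}$, and $\Psi$ acts on them by $\sigma^2$ on coefficients. On $V$ we
have $\Psi=F^2$. By \eqref{lemma:F-bundles} and Dieudonn\'e--Manin, for
sufficiently divisible $d$ and $q=p^d$, the bundle $V$ has a model
$V_0=\bigoplus_jV_{0,j}$ over $\Q_q$, where $V_{0,j}$ consists of the local
sections on which $F^d=p^j$. Since $\cG$ commutes with $F$ and fixes $\Q_q$,
it acts on the pair $(\PP'_{\Q_q},V_0)$ by algebraic automorphisms, which lie
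over $\rho$.

Choose rational bases of the $V_{0,j}$, and write a basis of $W$ in reduced
echelon form over the field of meromorphic functions on $Y$. Since $W$ is
stable under $F^d$, and the echelon form is unique, each entry $h$ satisfies
$\sigma^d(h)=p^ih$ for some $i$. As $\sigma^d$ preserves Gauss norms, either
$h=0$ or $i=0$. So all the entries are fixed by $\sigma^d$.

Choose a point $y\in Y$, rational over a finite totally ramified extension
$L_1$ of $\Q_q$, at which the bases and the entries are regular. The fixed
field of $\sigma^d\otimes1$ on $L'\otimes_{\Q_q}L_1$ is $L_1$, so the entries
have Taylor coefficients in $L_1$. The map $\pi'$ identifies a small disc
about $y$ with a disc in $\PP'$. Over the latter, $W$ is an analytic section
$\gamma$ of the relative Grassmannian of $V_0$, and $\gamma$ is defined over
$L_1$.

\emph{Algebraicity.}
An open subgroup of $\St'$ preserves the small disc. Its preimage in $\cG$,
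acting by algebraic automorphisms of $V_0$, preserves the graph of $\gamma$.
Let $J$ be the closure of the image of this preimage in the $\Q_q$-points of
the linear algebraic group $\Aut(\PP',V_0)$. Then $J$ is a second countable
$p$-adic Lie group, and its Lie algebra is tangent to the graph of $\gamma$.

By \eqref{lemma:gross}, $J$ maps onto an open subgroup of
$\St'/\Z_p^\times$. So the $L_1$-span of its Lie algebra maps onto
$\mathfrak{sl}_2$. By Levi's theorem this map has a section, which integrates
to an algebraic action of $SL_2$ on $(\PP',V_0)$ over $L_1$. The vector fields
of this action are tangent to the graph of $\gamma$. Hence the orbit of
$\gamma(\pi'(y))$ has dimension one, and its stabilizer is a Borel subgroup.
The orbit is thus an algebraic section of the relative Grassmannian. It agrees
with $\gamma$ near $\pi'(y)$, since both are integral curves of one
non-vanishing vector field.

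By analytic continuation, $W=\pi'^*V_1$ on all of $Y$, for a subbundle
$V_1\subset V$. This property determines $V_1$, so $V_1$ is defined over
$L'$. It is stable under $F$, because $W$ is stable under $\varphi$.

\emph{Boundedness.}
We have extended $W$ to an analytic subbundle $\pi'^*V_1$ on $X'$, stable
under isogenies. In a $B'$-basis of $\iota^*M$, the ratios of its Pl\"ucker
coordinates are meromorphic on $X'$ and lie in $\cE^\dagger$ near the
boundary. They thus have finitely many poles, and become bounded after
multiplication by a polynomial. So they lie in $\Frac A'$, and $\pi'^*V_1$ is
the analytification of a direct summand of the $B'$-module $\iota^*M$. This is
the required subobject. The last statement follows from
\eqref{lemma:isoclinic}.
\end{proof}

\section{The proof of the theorem for simple modules}
\label{sec:simple}

The following completes the proof of (A).

\begin{prop}\label{prop:top-global}
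Let $M\in\cI$ be non-zero, with largest slope $c$. There is a subobject
$N\subset M$ of the form $\bigoplus_\lambda S_\lambda(Q)\otimes D_\lambda$
such that $\LL(N)$ is the part of $\LL(M)$ of slope $c$.
\end{prop}

Write $\LL_c$ for that part, and $\tau$ for the action of $\pi_1(U)$ on it.
By \eqref{prop:top-local}, $\Gal(K')$ acts on $\LL_c$ by a direct sum of
integer powers of $\chi$.

\begin{lemma}\label{lemma:algebraic}
The representation $\tau$ factors through an algebraic representation of
$GL(T_1)$.
\end{lemma}
\begin{proof}
By \eqref{lemma:inertia}, $\tau$ kills those elements of the inertia group
which act trivially on $T_1$. Consider a finite quotient of the image of
$\tau$, and the corresponding \'etale cover of $U$. By compactness, for large
$m$ the pullback of this cover to $S_{1,m}$ is unramified at the chosen prime
over $(u_1)$. By conjugation it is unramified at all such primes. The ring
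$S_{1,m}$ is regular and strictly henselian, so the pullback is trivial by
purity of the branch locus. Hence $\tau$ factors through a continuous
representation of $GL(T_1)\approx GL_{n-1}(\Z_p)$.

Choose a basis of $T_1$ adapted to $T'\oplus T_2$. The subgroup
$GL(T')=\mathrm{diag}(\Z_p^\times,1,\dots,1)$ acts by a sum of integer powers.
So the diagonal matrix units act semisimply, with integer eigenvalues, in the
derivative of $\tau$. It follows that $\tau$ has the same derivative as an
algebraic representation $\tau_0$, and that $\tau=\tau_0$ on $GL(T')$. It
remains to show that $\tau(e)=\tau_0(e)$ for each elementary matrix
$e=1+E_{ij}$, $i\neq j$. These two operators have the same $p^m$th power for
large $m$, so it is enough to prove that $\tau(e)$ is unipotent.

Let $x\colon A\ra\bar K_1$ be the generic point, and let $g\in\Gal(K_1)$ act
on $T_1$ by $e$. Let $C$ be the subgroup of order $p$ given by the $i$th basis
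vector. Then $g$ preserves $C$, so it fixes $x/C$. It acts on the Tate module
at $x/C$ by the matrix $e^p$. Since $s$ and $t$ are finite and flat, $x/C$
also exhibits $\bar K_1$ as an algebraic closure of $K_1$. The characteristic
polynomial of $g$ on the part of slope $c$ at $x/C$ is therefore that of
$\tau(e^p)$. (These polynomials have coefficients in $\Q_p$, and so are
unaffected by field automorphisms.) By \eqref{eq:isogeny-invariance}, it is
also that of $\tau(e)$.

Thus the $p$th power map permutes the eigenvalues of $\tau(e)$, which must be
roots of unity of order prime to $p$. As $\tau(e)^{p^m}$ tends to $1$, they
are all equal to $1$.
\end{proof}

\begin{proof}[Proof of \eqref{prop:top-global}]
By \eqref{lemma:algebraic} there is a module
$N=\bigoplus S_\lambda(Q)\otimes D_\lambda$ with $\LL(N)\approx\LL_c$. We
obtain an injective $\varphi$-equivariant map
$\alpha\colon\widetilde N\ra\widetilde M$.

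Let $M'_c\subset\iota^*M$ be the subobject of \eqref{prop:top-local}. Over
$\tE$, the map $\alpha$ is a $\varphi$-invariant section of
$\Hom(\iota^*N,M'_c)$, a module of the form
$\bigoplus_aQ'^{\,a}\otimes D_a$. The $\varphi$-invariants of
$Q'^{\,a}\otimes D_a\otimes\tE$ are the $\Gal(K')$-invariants of
$\chi^{-a}\otimes D_a^{F=1}$. They vanish for $a\neq0$, and they are defined
over $B'$ for $a=0$. Thus $\alpha$ is defined over $B'$. By
\eqref{lemma:gluing} it is defined over $B$, and by \S\ref{subsec:frobenius}
it is a morphism in $\cI$.
\end{proof}

\section{The proof of the theorem for extensions}
\label{sec:extensions}

It remains to prove (B). Let $N=S_\lambda(Q)\otimes D$ be simple, of slope
$c$, and consider an extension
\begin{equation}\label{eq:extension}
0\ra N\ra M\ra B\ra0.
\end{equation}
If $c<0$, the subobject of \eqref{prop:top-global} maps isomorphically to $B$.
If $c=0$, that subobject is all of $M$, so $M$ is semisimple. In both cases the
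extension splits. We assume from now on that $c>0$.

Then $\varphi-1$ is bijective on $N\otimes_AA^\ord$ and on $N\otimes_A\cE$.
Choose a lift $m\in M$ of $1$. There is a unique $g\in N\otimes_AA^\ord$ such
that $m+g$ is fixed by $\varphi$.

\subsection{The class on the transverse disc}

\begin{lemma}\label{lemma:injective}
Both of the maps
\[
\Ext^1_\cI(B,N)\ra\Ext^1_{\cI'}(B',\iota^*N)\ra
H^1(\PP',(\iota^*N)^\natural)^{F=1}
\]
are injective. The image of \eqref{eq:extension} in the middle group is
obtained from the Hodge class of $G'$ by a unique map
$b\colon\Omega'\ra\iota^*N$, and $b$ commutes with $\cG$.
\end{lemma}
\begin{proof}
An extension in the kernel of the second map has an analytic splitting, which
is defined over $B'$ by \eqref{lemma:bounded}. If \eqref{eq:extension} lies in
the kernel of the first, the splitting must be $m+g$. Then $g\in N$ by
\eqref{lemma:gluing}, and so $m+g$ splits \eqref{eq:extension}.

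By \eqref{eq:restriction}, $\iota^*N=\bigoplus_aQ'^{\,a}\otimes D_a$, where
the $D_a$ are isocrystals over $k$ on which $\cG$ acts through $GL(T_2)$. The
$F$-invariants in $H^1$ may be computed using the model of $\PP'$ over $L$.
There $\cG_0$ acts on $H^1(\PP',\cQ^a)\otimes D_a$ through $\rho$ on the first
factor. The commutator subgroup of $\St'$ is Zariski dense in $SL_2$, and
$H^1(\PP',\cQ^a)$ has no $SL_2$-invariants unless $a=-2$. Our class is
$\cG$-invariant, so by \eqref{lemma:gross} it lies in the summand $a=-2$.

Now $\Omega'$ is the product of $Q'^{\,-2}$ with an isocrystal of rank one, and
the Hodge class spans $H^1(\PP',\Omega_{\PP'})$. There are no non-zero maps in
$\cI'$ from $\Omega'$ to the other summands. This gives the existence and
uniqueness of $b$. Equivariance follows from uniqueness.
\end{proof}

Let $\widehat A$ be the completed local ring of $A$ at the prime $(p,u_1)$. The
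map $\iota$ extends to a faithfully flat map $\widehat A\ra A'$, under which
the maximal ideal $\mathfrak m$ of $\widehat A$ generates that of $A'$.

\begin{lemma}\label{lemma:line}
If $b\neq0$, then the line spanned by $b(\Omega')$ is defined over
$\Frac\widehat A$.
\end{lemma}
\begin{proof}
Choose a generator of $\Omega'$, and let $v$ be its image under $b$. The
construction of $g$, applied to the Hodge class of $G'$, gives an element of
$\Omega'\otimes\cE$, that is, a scalar $\epsilon\in\cE$. By
\eqref{lemma:injective} we have $g\equiv\epsilon v$ modulo $\iota^*N$.

We claim that $\epsilon\notin\Frac A'$. (This is a local form of a known
property of the Eisenstein series of weight $2$; compare \cite{CGJ95}.)
Otherwise the $\varphi$-stable complement to $\omega'$ in $H'\otimes\cE$ would
come from a direct summand of the $B'$-module $H'$. Since $A_1'$ embeds in
$\cE$, this summand would be a subobject, and it would map isomorphically to
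the simple object $Q'$. The tautological sequence on $\PP'$ would then split,
which it does not.

Choose a basis of $N$, of length $d$. After multiplying by powers of $p$, we may
assume that $g\in(A^\ord)^d$, $v\in A'^{\,d}$, $\epsilon\in\O_\cE$, and
$g\equiv\epsilon v$ modulo $A'^{\,d}$. The ideals
\[
J_j=\{\,a\in A'\mid a\epsilon\in A'+p^j\O_\cE\,\}
\]
decrease, and by the claim their intersection is $0$. By Chevalley's lemma they
tend to $0$ in the $\mathfrak m$-adic topology. Let $\Lambda_j$ be the kernel
of
\[
\widehat A^{\,d}\ra(\widehat A/p^j)[1/u_1]\big/(\widehat A/p^j),\qquad
\ell\mapsto\ell\cdot g.
\]
By flatness, $\Lambda_jA'=\{\,\ell\in A'^{\,d}\mid\ell\cdot v\in J_j\,\}$. Let
$v^\perp\subset A'^{\,d}$ be the annihilator of $v$. The Artin--Rees lemma
shows that for each $i$ and all large $j$,
\[
(\Lambda_j+\mathfrak m^i\widehat A^{\,d})A'=v^\perp+\mathfrak m^iA'^{\,d}.
\]
So the image of $v^\perp$ modulo $\mathfrak m^i$ descends to
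$\widehat A/\mathfrak m^i$. By faithful flatness these descents are unique, and
each maps onto the one before. Their inverse limit is a submodule
$\Lambda\subset\widehat A^{\,d}$ such that $\Lambda A'$ and $v^\perp$ agree
modulo every $\mathfrak m^i$. Hence $\Lambda A'=v^\perp$, and the lemma
follows.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of \textup{(B)}]
By \eqref{eq:restriction}, $\Omega'$ is a summand of $\iota^*\Omega$, and the
Hodge class of $G$ restricts to the image of the Hodge class of $G'$. In view
of \eqref{lemma:injective}, it suffices to show that $b$ is the restriction of
a map $\Omega\ra N$. We may suppose that $b\neq0$.

We have $\LL(\Omega)=T_1\otimes\LL(\omega)$, and $\Omega'$ corresponds to
$T'\otimes\LL(\omega)$. Let $Y$ be the $\Q_p$-vector space of maps of
isocrystals $\LL(\omega)\ra\LL(N)$. It is an algebraic representation of
$GL(T_1)$, and $b$ gives a non-zero map
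\[
\beta\colon T'\ra Y.
\]
The automorphisms of $\bar K'$ which extend elements of $\cG$ fix $K_1$, and
their image in $GL(T_1)$ is $GL(T')\times GL(T_2)$. Since $b$ commutes with
$\cG$, the map $\beta$ is equivariant for this subgroup.

Let $\widehat K_1\subset K'$ be the completion of $K_1$ at $(u_1)$. The
$p$-completion of $\widehat A[1/u_1]$ is a Cohen ring of $\widehat K_1$, and
the $u_j$ are a $p$-basis of this field. A map from a Cohen ring which lifts a
given map of residue fields is determined by the images of a lifted $p$-basis,
and these lifts may be prescribed arbitrarily. The images of the $u_j$ lie in
$\widetilde A$. So $\widehat A\ra W(K'^{\,\perf})$ factors through
$W(\widehat K_1^\perf)$.

By \eqref{lemma:line}, the line spanned by $\beta(T')$ is therefore stable
under the decomposition group $\Gal(\widehat K_1)$. By (c) of
\S\ref{subsec:monodromy}, it is stable under the parabolic subgroup of
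$GL(T_1)$ which preserves $T'$. Thus it is a highest weight line, and its
weight is the highest weight of $T_1$. It follows that $\beta$ extends to an
equivariant map $T_1\ra Y$, that is, to a map $\LL(\Omega)\ra\LL(N)$. Since
$\LL$ is fully faithful on modules of the form $S_\lambda(Q)\otimes D$, this
comes from a map $\Omega\ra N$, which restricts to $b$.
\end{proof}

By \eqref{prop:reduction}, this proves (1) of \eqref{main-thm}.

\section*{Appendix: Isogeny modules at height $2$}

We prove (4) of \eqref{main-thm}. Let $n=2$. Full faithfulness follows from
\eqref{prop:reduction} and \S\ref{subsec:monodromy}. Write
$\Theta=\Omega^\vee=\Hom_B(\omega,Q)$. We will construct extensions of $B$ by
$\Theta$ for a standard supersingular curve over $\F_{p^2}$, and show that
they remain independent over $k$.

Let $A_{1,1}$ classify composable pairs of isogenies of degree $p$. The main
theorem of \cite{Rez11}, applied to the universal deformation of the curve,
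gives two facts. First, the modular isogeny complex of degree $p^r$ has
cohomology only in degree $r$, and that cohomology is projective. Thus
$\Gamma$ is generated by operations of degree $p$, subject to quadratic
relations. Second, restriction to the pairs consisting of an isogeny and its
dual induces an isomorphism
\[
A_{1,1}/A_2\approx A_1/s(A).
\]
If $f$ is a deformation of Frobenius, then so is $f'=-\widehat f$, and
$f'f=-p$. The two facts show that a map $f^*\colon t^*M\ra s^*M$ over $A_1$,
with $M$ finite free over $B$, makes $M$ a $\Gamma$-module whenever $f^*f'^*$
is the identity.

The rule $f\mapsto f'$ is an involution $w$ of $A_1$ which exchanges $s$ and
$t$. Since $-p$ acts trivially on $\Theta$, the formula $(wc)(f)=f^*c(f')$
defines a semilinear involution of $s^*\Theta$. Given $c\in s^*\Theta$ with
$wc=-c$, put
\[
M_c=\Theta\oplus Be,\qquad f^*e=e+c(f).
\]
Then $f^*f'^*$ is the identity, so $M_c$ is an isogeny module.

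There is a non-zero $c_0$ with $wc_0=-c_0$. Indeed, take any $c\neq0$; if
$c-wc=0$, then $(s(u_1)-t(u_1))c$ will do, and otherwise $c-wc$ will. The
elements
\[
c_i=(s(u_1)+t(u_1))^i\,c_0,\qquad i\geq0,
\]
also satisfy $wc_i=-c_i$.

Now extend scalars to $k$ and restrict to $A^\ord$, a discrete valuation ring
with residue field $k\laurser{u_1}$. The module $\Theta$ has rank one and slope
$-1$. In a basis, Frobenius acts on it as $p^{-1}a\varphi$, with $a$ a unit of
$A^\ord$. So an extension of $B$ by $\Theta$ has an invariant in $C[1/p]$,
linear in its class, where
\[
C=A^\ord/(a\varphi-p)A^\ord .
\]
As $a\varphi$ is injective modulo $p$, the group $C$ has no $p$-torsion, and
$C/p=k\laurser{u_1}/\bar a\,k\laurser{u_1^p}$.

Scale $c_0$ by a power of $p$ so that its image in $A^\ord$ is a unit, and let
$\nu$ be the $u_1$-adic valuation of its reduction. Since $s(u_1)+t(u_1)$
reduces to $u_1+u_1^p$, the reduction of $c_i$ has valuation $\nu+i$. Consider
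the infinitely many $i$ for which $\nu+i$ is not congruent modulo $p$ to the
valuation of $\bar a$. The corresponding $c_i$ are linearly independent over
$\F_p$ in $C/p$, and hence over $\Q_p$ in $C[1/p]$. So $\Ext^1_\cI(B,\Theta)$
has infinite dimension.

The modules $B$ and $\Theta$ are simple and non-isomorphic, each with
endomorphism ring $\Q_p$. Distinct lines in $\Ext^1_\cI(B,\Theta)$ thus give
non-isomorphic modules, and there are uncountably many such lines. None of
these modules comes from $\cH$, by full faithfulness and
\eqref{lemma:F-bundles}, because the tangent bundle of a projective line has no
first cohomology. \qed

\end{document}
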